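\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\A}{\mathcal A}
\newcommand{\Hi}{\mathcal H}
\newcommand{\Sy}{\mathcal S}
\newcommand{\Ze}{\mathcal Z}
\newcommand{\F}{\mathcal F}
\newcommand{\I}{\mathcal I}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathsf Q}
\newcommand{\cc}{\mathbf c}
\newcommand{\OP}{\mathrm{OP}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\ox}{\otimes}
\newcommand{\so}{\mathfrak{so}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\LIM}{LIM}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\ad}{ad}

\title{Nonperturbative Noncommutative Rigidity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
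Hawkins found that only very special metrics admit noncommutative deformations. I show that rigidity follows from Connes' axioms alone, with no deformation and in every dimension $p$. A real spectral triple satisfying the order one, finiteness, strong regularity and orientability axioms has a smooth Levi-Civita connection, and its curvature is central. If the center of the algebra is trivial, then the geometry is locally homogeneous, and its Dirac operators lie in a finite dimensional space modulo limits of potentials. In general, wherever the von Neumann algebra is of type~II, the curvature invariants depend on at most $p-2$ variables. This bound is sharp.
\end{abstract}
\maketitle

\section{Introduction}
Connes' axioms \cite{con1} say what a noncommutative Riemannian manifold should be, but examples remain scarce. Apart from spaces that are commutative up to matrices, they are variations on the noncommutative torus and the isospectral deformations of \cite{c-l}. These all start from a metric with continuous symmetries.

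Hawkins \cite{haw1} proposed an explanation. If a metric extends to a smooth family of noncommutative geometries, then it must satisfy differential equations involving the Poisson structure, and he argued that too few degrees of freedom survive for gravity to propagate. In \cite{haw2} he added one more obstruction and solved the equations on compact Riemannian manifolds: the Poisson bivector is locally built from commuting Killing vectors. These results concern the first terms of a power series. As he pointed out in \cite{haw1}, nonperturbative noncommutativity might escape them. A geometry that is not near any manifold has no Poisson structure, and no classical metric to constrain.

I show here that such geometries are rigid too. Let $(\A,\Hi,D,J)$ be any geometry of dimension $p$, in the sense of Definition~\ref{geometry}.
\begin{enumerate}
\item There is a smooth Levi-Civita connection, and its curvature and all covariant derivatives of the curvature are central (Theorems \ref{Smooth}--\ref{Cartan}).
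\item If $\A$ has trivial center, then these are the curvature tensors of a locally homogeneous Riemannian manifold. The first order operators on spinors, and hence all possible Dirac operators, lie in a finite dimensional space modulo limits of potentials (Theorem~\ref{Homogeneous}).
\item On the type II part of $\A''$, any central $z_1,\dots,z_{p-1}\in\A$ satisfy
\[dz_1\wedge\dots\wedge dz_{p-1}=0\]
(Theorem~\ref{Killing}). This applies to all scalar curvature invariants.
\end{enumerate}
On a manifold, the number of independent curvature scalars is the codimension of the generic orbit of the local Killing vectors \cite{c-o}. So (3) is the nonperturbative counterpart of the existence of two Killing vectors.

The published reconstruction theorems assume that the algebra is commutative \cite{con2}, almost commutative \cite{cac1}, or commutative up to a twist by a given torus action \cite{cac2}. Constructions of noncommutative Levi-Civita connections \cite{b-m,b-g-l,m-r} take as input a projective bimodule of $1$-forms, together with a braiding, a splitting of the $2$-tensors, or central generators. That a central frame forces the metric coefficients to be central is familiar from Madore's work \cite{mad}. None of these structures is assumed here, and the main difficulty is to show that they exist \emph{smoothly}. I use the pseudodifferential calculus of \cite{c-m}. Lemma~\ref{Euler} is a local form of the algebra behind Connes' character formula; compare the heat trace estimates in \cite{c-r-s-z}.

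In Section \ref{Geometries}, I state the axioms. In Section \ref{Integration}, I turn orientability into a scaling identity for integrals over momentum space. This is used in Section \ref{Forms} to find a measurable cotangent bundle, which is shown to be smooth in Section \ref{Metric}. Section \ref{Curvature} treats curvature, Section \ref{Rigidity} contains the rigidity theorems, and Section \ref{Examples} gives examples.

\subsection{Notation}
Tensor products of bimodules are over $\A$. I write $M=\A''$, and $\Ze(\cdot)$ for the center of an algebra. In a Hilbert bimodule, $\Pi$ is the projection onto the central vectors. It is a limit of averages of conjugations by unitaries, it kills commutators, and it commutes with bimodule maps. A derivation into a Hilbert bimodule is \emph{approximately inner} if it is a pointwise norm limit of inner derivations, and $\simeq$ means equality modulo these. The sign $\lesssim$ means $\le$ up to a constant.

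\section{Geometries}\label{Geometries}
\begin{definition}\label{geometry}
A \emph{geometry} of dimension $p\ge1$ is a real spectral triple $(\A,\Hi,D,J)$ over a unital pre-$C^*$-algebra, with a grading $\gamma$ if $p$ is even and $\gamma=1$ if $p$ is odd, that has the following properties. Put $S=\bigcap_m\dom D^m$ and $\psi a=Ja^*J^{-1}\psi$.
\begin{enumerate}
\item \emph{Summability.} Some power of $(1+D^2)^{-1}$ is trace class.
\item \emph{Order one.} Each $a\in\A$ and $[D,a]$ belongs to the algebra $B$ of endomorphisms of the right module $S$.
\item \emph{Finiteness.} $S\cong e\A^n$ as a right module, for a projection $e$, and $\langle\psi,\chi\rangle=\tau(\sum\psi_i^*\chi_i)$ for a faithful positive trace $\tau$.
\item \emph{Strong regularity.} $B$ lies in the domain of every power of $[|D|,\cdot\,]$.
\item \emph{Orientability.} There is a Hochschild cycle $\cc\in Z_p(\A,\A)$ with $\sum_\cc a_0[D,a_1]\cdots[D,a_p]=\gamma$.
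\end{enumerate}
\end{definition}
These are the conditions of \cite[Theorem 1.1]{con2}, with commutativity replaced by the real structure. I do not need $\cc$ to be antisymmetric, $\tau$ to be the Dixmier trace, or Poincar\'e duality.

The cycle condition is used through the identity
\begin{equation}\label{cob}
\sum_\cc a_0\,(b\psi)(a_1,\dots,a_p)=\pm\sum_\cc[a_0\psi(a_1,\dots,a_{p-1}),a_p]
\end{equation}
for a Hochschild coboundary $b\psi$ with values in any bimodule. Recall that a product of a coboundary with derivations is a coboundary.

\subsection{Bundles}
A \emph{bundle} is a finite direct sum of tensor powers $S^{\ox k}$, $k\ge0$. Since $J$ identifies $S$ with its conjugate, $B\cong S\ox\bar S$ is a bundle. It also follows that every statement below has a \emph{mirror image}, with left and right exchanged.

A bundle $E$ has a Hilbert completion $L^2E$. Each $x\in E$ gives operators $L_xy=x\ox y$ and $R_xy=y\ox x$. By finiteness there are finite frames with $\sum L_{u_j}L_{u_j}^*=1$ and $\sum R_{u'_j}R_{u'_j}^*=1$. For an operator $T$ between bundles, put
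\[1_E\ox T=\sum L_{u_j}TL_{u_j}^*,\qquad T\ox1_E=\sum R_{u'_j}TR_{u'_j}^*.\]
If $T$ commutes with the left (respectively right) action modulo some ideal, then these obey the usual rules modulo that ideal.

A \emph{left multiplier} is a bounded operator $w:L^2E\to L^2F$ commuting with the right action. It is \emph{smooth} if $wE\subset F$. Smooth left multipliers form the bundle $F\ox\bar E$, and general ones are the bounded vectors of its completion. The Hilbert norm is $\|w\|_2^2=\tr w^*w$, where $\tr w=\sum\langle u_j,wu_j\rangle$. Right multipliers are the mirror image. A \emph{bimodule map} is a multiplier of both kinds, and need not be smooth. A \emph{potential} is the sum of a left and a right multiplier; inner fluctuations of $D$ are examples.

Let $\iota:\A\to B$ be the inclusion. The central element $\kappa=\iota^*\iota\in\A$ is invertible, because contraction of $\bar S\ox S$ is a bounded left inverse of $\iota\ox1_S$. Define a $*$-derivation $d:\A\to B$ and operators on each bundle $E$ by
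\[da=i\kappa^{-1/4}[D,a]\kappa^{-1/4},\qquad \nabla_l=d\ox1_E,\qquad\nabla_r=1_E\ox d.\]

\subsection{Pseudodifferential Calculus}
A positive self-adjoint operator $\Delta$ gives $\Lambda=(1+\Delta)^{1/2}$ and Sobolev spaces $H^s$. The class $\OP^k$ consists of those $T$ for which $\ad_\Delta^jT:H^{s+k+j}\to H^s$ is bounded for all $j$ and $s$. Orders add under composition, $\ad_\Lambda$ preserves them, and changing $\Delta$ by an element of $\OP^1$ changes neither $H^s$ nor $\OP^k$; see \cite{c-m,con2}. I write $\doteq$ for equality modulo $\OP^{-1}$.

\begin{lem}\label{Calculus}
Each bundle $E$ carries a finitely summable $\Delta$ with $\bigcap H^s=E$, equal to $D^2$ on $S$, such that all smooth multipliers are in $\OP^0$ and $d\in\OP^1$. Both $\Delta_l=\nabla_l^*\nabla_l$ and $\Delta_r=\nabla_r^*\nabla_r$ equal $\Delta$ modulo $\OP^1$.
\end{lem}
\begin{proof}
With a frame of $S$, define left linear isometries $W:B\to S^n$, $b\mapsto(bu_j)$, and $V=W\iota\kappa^{-1/2}:\A\to S^n$. Thus every bundle is a left module summand of some $S^n$. Compressing $D^2$ gives a ``left'' calculus. By strong regularity and $J$, smooth right multipliers have order $0$ in it. Its mirror image is the ``right'' calculus.

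Since $[D,a]u_j=D(au_j)-aDu_j$, we have $Wd=iDV$ modulo order $0$ in the left calculus. Hence $d^*d$ defines the left calculus on $\A$. But $d^*d$ commutes with $a\mapsto a^*$, so the two calculi agree on $\A$. They agree on $S$ by definition. So for $\psi\in S$, the map $R_\psi:\A\to S$ has order $0$ in the right calculus, and therefore so does $R_\psi=1_E\ox R_\psi$ on any $E$. These maps and their adjoints generate all smooth right multipliers. The last statement follows from the case $E=\A$ by using frames.
\end{proof}

For $0<h\le1$ put $r=(1+h^2\Delta)^{-1}$. Then $h^jr$ is bounded in $\OP^{-j}$ for $j=0,1,2$. For $T\in\OP^k$ the resolvent identity gives
\begin{equation}\label{res}
[r^N,T]=-Nh^2[\Delta,T]r^{N+1}+h^4T_hr^{N+2},
\end{equation}
with $T_h$ bounded in $\OP^{k+2}$. Likewise $r^nTr^{-n}$ is bounded in $\OP^k$ for each integer $n$.

\begin{definition}
A continuous linear map $Z:E\to F$ is a \emph{first order operator} if $[[Z,L_a],R_b]=0$ for all $a,b\in\A$.
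\end{definition}
Examples are $D$, $\nabla_l$, $\nabla_r$, and continuous derivations. No bound on the analytic order is assumed.

\section{Integration}\label{Integration}
For a large even integer $N$, put
\[\rho=\rho_h=h^pr^N,\qquad\tilde\rho=2Nh^2r\rho,\qquad\check\rho=r^{-2}\rho,\]
so that $h\partial_h\rho=p\rho-\Delta\tilde\rho$. On a manifold, the symbol of $h\partial_h\rho$ is a divergence in momentum space, and momentum derivatives are commutators with functions. Orientability makes this true in general.

\begin{lem}\label{Euler}
On any bundle,
\[h\partial_h\rho=\sum_i[L_{b_i},T_i\rho]+hT_0\rho\]
for finitely many self-adjoint $b_i\in\A$, with $T_i$ bounded in $\OP^1$ and $T_0$ bounded in $\OP^0$, uniformly in $h$.
\end{lem}
\begin{proof}
It is enough to treat $S$, since by \eqref{res} the identity can be compressed by a left linear isometry $E\to S^n$. Write $\sim$ for equality up to terms of the stated form, and $a'=[D,a]$. Apply \eqref{cob} to $\psi=a_1'\cdots a_{p-1}'D\rho$, and then use \eqref{res}:
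\[0\sim\gamma\sum_\cc a_0a_1'\cdots a_{p-1}'[D\rho,a_p]\sim\rho-\tfrac12W\tilde\rho,\]
where $W=\gamma\sum_\cc a_0a_1'\cdots a_{p-1}'D[D^2,a_p]$. It remains to show that $W=\frac2p\Delta$ modulo $\OP^1+[\A,\OP^2]$.

In $\OP^0/\OP^{-1}$, the element $\hat D=D\Lambda^{-1}$ is an involution commuting with $\A$. Split $a'=a^++a^-$ into derivations that commute and anticommute with $\hat D$. Then $a^+=\hat D\ad_\Lambda a$, and $W\Lambda^{-2}=2\gamma\sum_\cc a_0a_1'\cdots a_{p-1}'a_p^+$. Up to constants, $a^+b^+$ is the coboundary of $\ad_\Lambda^2a$, and $a^+b^--a^-b^+$ is the coboundary of $\hat D\ad_\Lambda a^-$. Consider the words $\sum_\cc a_0a_1^\pm\cdots a_p^\pm$ modulo commutators with $\A$. By \eqref{cob}, those with two or more plus signs vanish, and those with one plus sign are all equal. Since $\hat D\gamma\hat D=(-1)^{p-1}\gamma$, the words with an odd number of plus signs sum to $\gamma$. So each word with one plus sign equals $\gamma/p$.
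\end{proof}

\begin{lem}\label{Estimates}
The following hold for sufficiently large $N$.
\begin{enumerate}
\item[(a)] For positive multipliers $w$, we have $\tr w\lesssim\Tr(w\rho)\lesssim\tr w$ uniformly in $h$ and $w$, and $\Tr(w\rho)$ converges as $h\to0$.
\item[(b)] If $Z$ is bounded from a given $H^s$ to $L^2$, and the $[Z,L_{b_i}]$ are bounded, then uniformly in $Z$,
\[\|Z\rho_h^{1/2}\|_\HS\lesssim\|Z\rho_1^{1/2}\|_\HS+h^{-1}\sup_{i,t}\|[Z,L_{b_i}]\check\rho_t^{1/2}\|_\HS.\]
\end{enumerate}
\end{lem}
\begin{proof}
(a) By Lemma \ref{Euler} or its mirror image, $|\partial_h\Tr(w\rho)|\lesssim\Tr(w\rho)$. So it suffices to take $h=1$. The lower bound holds because the frame is smooth. For the upper bound, expand in eigenvectors $e_n$ of $\Delta$. We have $\langle e_n,we_n\rangle\lesssim\|L_{e_n}\|^2\tr w$, and $\|L_x\|$ is bounded by a Sobolev norm of $x$, by the closed graph theorem.

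(b) Let $m=\|Z\rho^{1/2}\|_\HS$, and let $\beta$ be the supremum. For $b=L_{b_i}$,
\[\Tr(Z[b,T_i\rho]Z^*)=\Tr\bigl([Z,b]T_i\rho Z^*-ZT_i\rho[Z,b]^*\bigr)=O(\beta m/h).\]
Lemma \ref{Euler} now gives $|\partial_hm|\lesssim\beta h^{-2}+m$. Integrate from $h$ to $1$.
\end{proof}

\begin{lem}\label{Order}
Let $Z$ be a first order operator, or a derivation $\A\to L^2E$ such that $\|L_{Za}\|$ is bounded by a Sobolev norm of $a$. Then $Z$ has norm $O(\lambda)$ on the spectral subspace $\Lambda\le\lambda$.
\end{lem}
\begin{proof}
Since $Z(au'_j)=[Z,L_a]u'_j+aZu'_j$, it suffices to treat derivations. Let $w$ be a right multiplier. Then $[wZ,L_b]=wL_{Zb}$, where $Zb=\sum m_ju'_j$ with $m_j\in M$ commuting with $w$. Lemma \ref{Estimates} gives
\[\|wZ\rho^{1/2}\|_\HS\lesssim h^{-1}\|w\|_2,\]
the term with $\rho_1$ being estimated as in part (a).

For a smooth right multiplier $w$, the operator $\nabla_lw-(1\ox w)\nabla_l$ is again one, and depends on $w$ through an operator of order $1$. By induction $\nabla_l^kR_x=\sum_j(P_jx)\nabla_l^{k-j}$ for $x\in\A$, where $P_j$ has order $j$ and takes values in right multipliers. The operators $\nabla_l^k$ control the Sobolev norms, so Lemma \ref{Estimates}(a) gives $\|\rho^{-1/2}R_x\rho\|_\HS\lesssim\|r^{-N/2}x\|$. With $y=Zx$ we have $R_y=ZR_x-R_xZ$, and hence
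\[\|y\|^2\lesssim\Tr\bigl(R_y^*(ZR_x-R_xZ)\rho\bigr)\lesssim h^{-1}\|y\|\,\|r^{-N/2}x\|.\]
Take $h=1/\lambda$.
\end{proof}
Summing over dyadic blocks shows that $Z\Lambda^{-2}$ is compact and $hZr$ is uniformly bounded. From now on $N$ is fixed and large.

\subsection{Symbols}
Let $\LIM f(h)$ be the limit of $|\log\epsilon|^{-1}\int_\epsilon^1f\,dh/h$ along a fixed ultrafilter $\epsilon\to0$. Let $\Sy$ be the $*$-algebra generated by $\OP^0$ and all multipliers, and put $\varphi(T)=\LIM\Tr(T\rho)$. This is unchanged if $\Delta$ is changed by $\OP^1$. For $T\in\Sy$ and $f\in C_c^\infty(0,\infty)$,
\begin{equation}\label{comm}
h^{p/2}\|[T,f(h\Lambda)]\|_\HS\to0.
\end{equation}
Indeed, for $T\in\OP^0$ the commutator has norm $O(h)$ and rank $O(h^{-p})$, and multipliers can be approximated by smooth ones using Lemma \ref{Estimates}(a). By approximation, \eqref{comm} also holds with $\rho^{1/2}$ or $\check\rho^{1/2}$ in place of $h^{p/2}f(h\Lambda)$. So $\varphi$ is a trace on $\Sy$.

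Write $T\equiv0$ if $\varphi(T^*T)=0$. These elements form an ideal containing $\OP^{-1}$. By Lemma \ref{Estimates}(a) there are $\varphi$-preserving conditional expectations $\E_L$ and $\E_R$ of $\Sy$ onto the left and the right multipliers. If $T$ commutes with both actions modulo $\equiv$, then $\E_LT$ and $\E_RT$ are bimodule maps with the same pairing against all bimodule maps. They are therefore equal, and I write $\E T$. This operation commutes with $1_E\ox\,\cdot\,$ and with $\,\cdot\ox1_E$.

\section{One-Forms}\label{Forms}
The unit covector is represented by $\xi=-i\,d\Lambda^{-1}:\A\to B$. On a bundle $E$, put $\xi_l=\xi\ox1_E$ and $\xi_r=1_E\ox\xi$. Define a bimodule map $g:\A\to B\ox B$ by $g^*L_\omega=L_{\omega^*}^*$; it makes $B$ self-dual. Since $d$ is a $*$-derivation, $L^*_{\omega^*}d+d^*L_\omega=L_{d^*\omega}$. With Lemma \ref{Calculus} this gives
\begin{equation}\label{real}
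\xi^*\xi\doteq1,\qquad\xi^*\doteq g^*(1\ox\xi)\doteq g^*(\xi\ox1).
\end{equation}
Let $\delta$ and $\delta_l$ be the derivations $i[\Lambda,\cdot\,]$ formed with $\Delta_r$ and $\Delta_l$. They play the role of the geodesic flow. Expanding commutators with $\nabla^*\nabla$ in frames and using \eqref{real} gives, for $L_x:\A\to E$ and $a\in\A$,
\begin{equation}\label{flow}
\begin{aligned}
\delta L_x&\doteq\xi_r^*L_{\nabla_rx},&\delta L_a&\doteq\xi_r^*[\nabla_r,L_a],\\
\delta R_a&\doteq\xi_r^*R_{da},&\delta_lL_a&\doteq\xi_l^*L_{da}.
\end{aligned}
\end{equation}

\begin{thm}\label{Symbol}
The bimodule map $C=p\,\E(\xi\xi^*)$ is a projection. Let $\Omega\subset L^2B$ be its range.
\begin{enumerate}
\item[(a)] If $T$ is a bimodule map and $TL_{da}\simeq0$, then $T(C\ox1)=0$.
\item[(b)] For each first order operator $Z:E\to F$ there is a unique bimodule map $T_Z:\Omega\ox E\to L^2F$ with $[Z,L_a]\simeq T_ZL_{da}$. Moreover,
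\begin{equation}\label{mean}
h\|(Z-T_Z\nabla_l)\rho^{1/2}\|_\HS\to0.
\end{equation}
\end{enumerate}
\end{thm}
I call $T_Z$ the \emph{symbol} of $Z$. Maps defined on $\Omega$ are extended by $0$ on $\Omega^\perp$.
\begin{proof}
Let $Z$ be any operator with $hZr$ uniformly bounded and all $[Z,L_a]\in\Sy$. Then $Z\nabla_l^*\tilde\rho$ is a uniformly bounded operator times $\check\rho$. By \eqref{comm}, the functional $\LIM\Tr(wZ\nabla_l^*\tilde\rho)$ of a left multiplier $w$ is $O(\tr|w|)$. So it equals $\varphi(wT_Z)$ for a left multiplier $T_Z$. This is a bimodule map, since $[Z\nabla_l^*\tilde\rho,L_a]$ is $O(h)$ in trace norm.

Define $\theta_h\in L^2(F\ox\bar E)$ by $\varphi(w\theta_h)=\Tr(wZ\rho)$. By \eqref{res} and \eqref{flow},
\[\varphi(w[\theta_h,a])=\Tr(w[Z,L_a]\rho)-\Tr(wZ\nabla_l^*\tilde\rho L_{da})+O(h\|w\|_2).\]
Each term is $O(\|w\|_2)$. Taking $\LIM$, and passing from weak to norm convergence by convex combinations, gives
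\begin{equation}\label{Stein}
\E_L[Z,L_a]\simeq T_ZL_{da}.
\end{equation}
Since $\LIM$ annihilates $h\partial_h$ of a bounded function, we may replace $\Delta\tilde\rho$ by $p\rho$ in it. Hence
\begin{equation}\label{Stein2}
T_Z=p\,\E(-iZ\Lambda^{-1}\xi_l^*)\qquad\text{if }Z\in\OP^1.
\end{equation}
In particular, $T_d=C$.

Suppose that the commutators $[Z',L_a]$ are left multipliers and $[Z',L_a]\simeq0$. Applying Lemma \ref{Estimates}(b) to $Z'-\theta$, for suitable left multipliers $\theta$, gives $h\|Z'\rho^{1/2}\|_\HS\to0$. For $Z'=Z-T_Z\nabla_l$ this is \eqref{mean}. For $Z'=T\nabla_l$ as in (a), it implies $T\xi_l\equiv0$, because the spectral subspace $h\Lambda\le\epsilon$ contributes only $O(\epsilon^p)$ to $\Tr\rho$. Multiplying by $\xi_l^*$ and applying $\E$ proves (a). Finally, $(1-C)d\simeq0$ by \eqref{Stein}. Hence $C\xi\equiv\xi$ and $C^2=C$.
\end{proof}

Let $\sigma_E$ be the symbol of $\nabla_r$ on $E$. By \eqref{mean}, \eqref{Stein2} and their mirror images,
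\[\xi_r\equiv\sigma_E\xi_l,\qquad\xi_l\equiv\sigma_E^*\xi_r.\]
A bimodule map on $\Omega\ox E$ is determined by its composite with $\xi_l$ modulo $\equiv$. So $\sigma_E:\Omega\ox E\to E\ox\Omega$ is unitary, and $\sigma_{E\ox F}=(1\ox\sigma_F)(\sigma_E\ox1)$. For the same reason, the mirror image $T'_Z$ of the symbol satisfies
\begin{equation}\label{mirror}
T_Z=T_Z'\sigma_E.
\end{equation}

We have $(w\ox1)\xi_r\equiv\xi_rw$ for smooth left multipliers $w$, hence for all left multipliers by density. With the mirror identity, this shows that $\sigma_E$ is \emph{natural}: $(f\ox1)\sigma_E=\sigma_F(1\ox f)$ for every bimodule map $f$. Thus $\sigma_B$ restricts to a unitary $\sigma$ of $\Omega\ox\Omega$ satisfying the braid relation. Write $\sigma_j$ for its action on factors $j$ and $j+1$.

\begin{lem}\label{Interchange}
If $T\in\OP^0$ commutes with the right action modulo $\equiv$, then so does $\delta T$, and $(T\ox1)\xi_r\equiv\xi_rT$.
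\end{lem}
\begin{proof}
Since $\varphi\circ\delta=0$, we have $\varphi(\delta U^*\delta U)=-\varphi(U^*\delta^2U)$ for $U\in\OP^0$. So $\delta$ respects $\equiv$. Applying it to $[T,R_a]\equiv0$ gives
\[KR_{da}\equiv-[\delta T,R_a],\qquad K=T\xi_r^*-\xi_r^*(T\ox1).\]
Thus the derivation $\E_R(K^*K)R_{da}$ is inner. The mirror image of Theorem \ref{Symbol}(a) gives $\E_R(K^*K)(1\ox C)=0$. But $K(1\ox C)\equiv K$, so $K\equiv0$. This proves the first claim, and the second follows on replacing $T$ by $T^*$.
\end{proof}

Put $\xi^k=(\xi^{k-1}\ox1)\xi$ and $m_k=\E\xi^k$. The lemma gives $\sigma\xi^2\equiv\xi^2$. By \eqref{real},
\begin{equation}\label{rot}
m_{k+1}=(\E(\xi^k\xi^*)\ox1)g.
\end{equation}
So $(C\ox1)g=pm_2$ takes values in $\Omega\ox\Omega$ and makes $\Omega$ self-dual. In formulas on $\Omega$, I denote it by $g$ again. It satisfies $\sigma g=g$ and $g^*g=p\,\E(\xi^*\xi)=p$.

\begin{lem}\label{Tensors}
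There is a unitary tensor functor from representations of $\mathrm O(p)$ to Hilbert bimodules that takes $\mathbb C^p$, its flip and its metric to $\Omega$, $\sigma$ and $g$. For even $k$, it takes the $k$th moment of the unit sphere to $m_k$.
\end{lem}
\begin{proof}
Let $k$ be odd and $Z=\nabla_l^k\Lambda^{1-k}$ on $\A$. Using $\xi_lL_\omega\equiv(\sigma_B^*\ox1)L_\omega\xi_l$ and \eqref{flow},
\[i^{1-k}[Z,L_a]\equiv\sum_{j=0}^{k-1}\sigma_j^*\cdots\sigma_1^*L_{da}\xi^{k-1}-(k-1)\xi^k\xi^*L_{da}.\]
Then \eqref{Stein}, \eqref{Stein2} and Theorem \ref{Symbol}(a) give, on $\Omega$,
\begin{equation}\label{Wick}
(p+k-1)\,\E(\xi^k\xi^*)=\sum_{j=0}^{k-1}\sigma_j^*\cdots\sigma_1^*(1\ox m_{k-1}).
\end{equation}
For $k=3$ it follows that $(1+\sigma_1^*+\sigma_2^*\sigma_1^*)(1\ox g)$ is fixed by $\sigma_1$. The third term is fixed by itself, by the braid relation and $\sigma g=g$. Hence $\sigma_1(1\ox g)=\sigma_1^*(1\ox g)$, and by duality $\sigma=\sigma^*$.

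So $\sigma$ and $g$ satisfy all the relations of Brauer diagrams with loop value $p$. These diagrams span the $\mathrm O(p)$-maps between tensor powers of $\mathbb C^p$. In either realization, a combination $f$ of diagrams vanishes exactly when the full contraction of $f^*f$ does, and that contraction is the same number in both. This gives the functor. Equations \eqref{rot} and \eqref{Wick} are the classical recursion for the moments.
\end{proof}
Identities of Euclidean tensor algebra can now be used freely for $\Omega$.

\section{Metric Structure}\label{Metric}
So far $\Omega$ and $\sigma$ are only measurable, and nothing can be differentiated. The aim of this section is to remove that defect.

Put $c(\omega)=\kappa^{1/4}\omega\kappa^{1/4}$, so that $c(da)=i[D,a]$, and regard $c$ also as a bimodule map $B\ox S\to S$. Then $iD-c\nabla_l$ is a smooth right multiplier, so $\hat D\doteq c\,\xi_l$. The mirror image is $\hat D\doteq c'\xi_r$, with $c':S\ox B\to S$. Write $c_k$ and $c'_k$ for the $k$-fold iterates.

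By \eqref{real} and $\hat D^2\doteq1$, the map $c_2-g^*\ox1$ annihilates $\xi^2\ox1_S$ modulo $\equiv$. Since $\E(\xi^2\xi^{2*})$ is invertible on symmetric tensors, we get the Clifford relation $c_2(1+\sigma)=2g^*$ on $\Omega\ox\Omega$.

\begin{lem}\label{Volume}
Let $v=\Pi\sum_\cc a_0\,da_1\ox\dots\ox da_p$. Then $\sqrt{p!}\,v$ is a unitary bimodule map $L^2\A\to\wedge^p\Omega$, and $c_p(v)=i^p\gamma$. For any continuous derivation $\partial$ into a bundle,
\begin{equation}\label{formula}
(T_\partial\ox1)v=\Pi\sum_\cc a_0\,\partial a_1\ox da_2\ox\dots\ox da_p.
\end{equation}
\end{lem}
\begin{proof}
By \eqref{cob}, such an expression vanishes if one of the derivations is approximately inner. This gives $v\in\Omega^{\ox p}$ and \eqref{formula}. Up to sign, the coboundary of $\nabla_rd$ is $da\ox db+[\nabla_r,L_a]db$, and that of $\theta d$ is $[\theta,L_a]db$ for a left multiplier $\theta$. So $(1+\sigma_B)(da\ox db)$ is a limit of coboundaries, and $v$ is antisymmetric. Since $\gamma$ is central, $c_p(v)=i^p\gamma$. The Clifford relation gives $p!\,v^*v=c_p(v)^*c_p(v)=1$. The bimodule $\wedge^p\Omega$ is invertible, so this isometry is onto.
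\end{proof}

\begin{lem}\label{Bounded}
The operators $(1-C)d$ and $\beta=\nabla_r-\sigma_E\nabla_l$ are potentials.
\end{lem}
\begin{proof}
On $S$, let $q_1=\frac i2(D^2-\Delta_l)\Lambda^{-1}\in\OP^0$. Then
\[[q_1,L_a]\doteq\tfrac12\{\hat D,c(da)\}-\xi_l^*L_{da},\]
where the braces are an anticommutator. Define a bimodule map on $L^2B$ by
\[\Theta\omega=p\,\E_L\bigl((\{\hat D,c(\omega)\}-2\xi_l^*L_\omega)\xi_r^*\bigr).\]
The derivation $\Theta d$ is inner, implemented by the bounded vector $2p\,\E_L(q_1\xi_r^*)$. So $\Theta C=0$ by Theorem \ref{Symbol}(a).

Let $\Omega'$ be $\Omega^\perp$ if $p$ is odd, and the part of $\Omega^\perp$ anticommuting with $\gamma$ if $p$ is even. It contains every $(1-C)da$. For bounded $\omega\in\Omega'$ and $b=c(\omega)$,
\[\Theta\omega=c'(b\ox1)+bc'\quad\text{on }S\ox\Omega.\]
By the mirror image of Lemma \ref{Volume}, $\gamma=c'_p(1\ox v')$ for a central $v'\in\Omega^{\ox p}$. Moving $b$ through the $p$ factors of $c'_p$ expresses $2\gamma b=\gamma b-(-1)^pb\gamma$ as a sum of $p$ terms, each containing $\Theta\omega$. So $\Theta$ is bounded below on $\Omega'$. Applying a left inverse to $\Theta d$ shows that $(1-C)d$ is inner, implemented by a bounded vector.

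On $E$, let $q_2=\frac i2(\Delta_r-\Delta_l)\Lambda^{-1}\in\OP^0$. By \eqref{flow}, $[q_2,L_a]\equiv\xi_r^*[\beta,L_a]$. Therefore
\begin{equation}\label{theta}
(1\ox C)[\beta,L_a]=[\theta,L_a],\qquad\theta=p\,\E_L(\xi_rq_2).
\end{equation}
So $(1\ox C)\beta-\theta$ is a right multiplier. The remainder of $\beta$ is $1_E\ox(1-C)d$, which is a potential by the first part.
\end{proof}

This lets us strengthen some of the identities from $\equiv$ to equality modulo compact operators. By the lemma, after adding operators bounded on $H^1$, the maps $\nabla_rd$ and $\nabla_ld$ have coboundaries $(1+\sigma_B)(da\ox db)$ and $(1+\sigma_B^*)(da\ox db)$, up to sign. Since $(1-C)d$ is inner, a further such addition replaces both by $(1+\sigma)(Cda\ox Cdb)$. So $\nabla_rd-\nabla_ld$ and $(1-\sigma)\nabla_ld$ differ from derivations by operators bounded on $H^1$. By Lemma \ref{Order}, $(1\ox\xi)\xi=\xi^2=\sigma\xi^2$ modulo compact operators. Induction on $k$ gives $\xi^k=(1\ox\xi^2\ox1)\xi^{k-2}$ modulo compact operators, with $\xi^2$ inserted in any position. Hence
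\begin{equation}\label{Calkin}
\sigma_j\xi^k-\xi^k\quad\text{and}\quad g_j^*\xi^k-\xi^{k-2}\quad\text{are compact,}
\end{equation}
where $g_j^*$ contracts factors $j$ and $j+1$. The measurable maps here act only on the left, so they never need to be commuted with $\xi$.

The next lemma says that smoothness along the geodesic flow implies smoothness. Let $\Q$ be the projection, in the Hilbert completion of $(\Sy,\varphi)$, onto the vectors that commute with the right action.

\begin{lem}\label{Regularity}
Let $T:\A\to E$ be in $\OP^0$, and let $z$ be a bounded vector. Suppose either that $\Q T=L_z$, or that $C$ is smooth and $\Q T=\xi_r^*L_z$ with $(1\ox C)z=z$. Then $z$ is smooth.
\end{lem}
\begin{proof}
Let $Uw=L_w$ in the first case. In the second, let $Uw=\xi_r^*L_w$ for $w=(1\ox C)w$. The form $(w',w)=\varphi(L_{w'}^*L_w)$ is equivalent to the given scalar product. For even $k$, define a symmetric operator $\mathsf P$ on smooth $w$ by
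\[(w',\mathsf Pw)=\varphi\bigl((Uw')^*\delta^kUw\bigr).\]
By Lemma \ref{Interchange}, $\Q$ fixes $\delta^kUw$. Therefore
\[(z,\mathsf Pw)=\varphi(T^*\delta^kUw)=\varphi\bigl((\delta^kT)^*Uw\bigr)=O(\|w\|),\]
so $z\in\dom\mathsf P^*$. It suffices to show that $\mathsf P$ is self-adjoint on $H^k$.

By \eqref{flow}, $\delta^kL_w\doteq(1\ox\xi^k)^*L_{\nabla_r^kw}$, up to compact operators and terms $T_jL_{\nabla_r^jw}$ with $j<k$ and fixed $T_j\in\OP^0$. So, up to an operator bounded on $H^{k-1}$, the operator $\mathsf P$ is $\nabla_r^k$ followed by contraction with $m_k$ in the first case, and with $m_{k+2}$ in the second. These moments are positive multiples of the sum over all pairings. By \eqref{Calkin} and \eqref{real},
\[\mathsf P=\alpha\Lambda^{k/2}G\Lambda^{k/2}+K\Lambda^k,\]
where $\alpha\neq0$ is real, $K$ is compact, and $G$ is $1$ in the first case and the compression of $1+k\,\xi_r\xi_r^*$ in the second. As $G$ is positive and invertible in $\OP^0$, the first term is self-adjoint on $H^k$ for the given scalar product. The second has relative bound $0$. So $\mathsf P\pm i\lambda:H^k\to L^2$ is onto for large $\lambda$, and a symmetric operator with this property is self-adjoint.
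\end{proof}

\begin{thm}\label{Smooth}
The projection $\Pi$ preserves every bundle. The maps $C$, $\sigma_E$, $v$, and the symbols of all first order operators are smooth. The potentials in Lemma \ref{Bounded} are sums of smooth multipliers.
\end{thm}
\begin{proof}
For smooth $x$ we have $\Q R_x=R_{\Pi x}=L_{\Pi x}$, so $\Pi x$ is smooth by Lemma \ref{Regularity}. Thus $v$ and the right side of \eqref{formula} are smooth. Contracting the last $p-1$ factors of $vv^*$ gives a nonzero multiple of $C$. The same contraction of $(T_\partial\ox1)vv^*$ gives that multiple of $T_\partial$. Hence $C$ and $T_\partial$ are smooth. A first order operator $Z$ is covered by taking $\partial a=[Z,L_a]$.

Call an element of $\Sy$ \emph{linear} if it is $\equiv\xi_r^*w+\xi_l^*w'$, for a left multiplier $w$ and a right multiplier $w'$. By \eqref{real} and the flips, a product of a potential with one factor $\xi_l$, $\xi_r$, $\hat D$ or their adjoints is linear. Suppose that $q\in\OP^0$ is linear. Then $\Q q=\xi_r^*w_0$, where $w_0=(1\ox C)w+\sigma_E\Pi w'$. Lemma \ref{Regularity}, applied to $qL_x$ for smooth $x$, shows that $w_0$ is smooth. Hence $\E_L(\xi_rq)$ and $\E_L(q\xi_r^*)$, which depend only on $\Q q$, are smooth. The map $\Theta$ and its left inverse are now smooth as well. So it remains to show that $q_2$ and $q_1$ are linear.

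Suppose that $Q\in\OP^1$ equals $\Lambda T_1+T_2\Lambda+Z'$ as a form on smooth vectors, where $T_i\in\Sy$ and $h\|Z'\rho^{1/2}\|_\HS\to0$. Then $Q\Lambda^{-1}\equiv T_1+T_2$. To see this, place $hQ$ between two cutoffs $f(h\Lambda)$ and use \eqref{comm}. Now, as forms,
\[\Delta_r-\Delta_l=\nabla_r^*\beta+\beta^*\nabla_r-\beta^*\beta-\nabla_l^*((1-C)\ox1)\nabla_l,\]
and the last two terms are bounded. So $q_2$ is linear, and $\theta$ in \eqref{theta} is smooth. Consequently $\nabla=(1\ox C)\nabla_r-\theta$ is smooth and satisfies
\begin{equation}\label{connection}
\nabla(axb)=a(\nabla x)b+\sigma_E(Cda\ox x)b+ax\ox Cdb.
\end{equation}

On $S$, put $D_0=-ic'\nabla$. By Lemma \ref{Bounded}, $Y=D-D_0$ is a potential, and
\[D^2=D_0^*D_0+DY+Y^*D-Y^*Y.\]
Up to smooth left multipliers, $\nabla^*=-(1\ox g^*)\nabla$ and $D_0^*=D_0$. The Clifford relation therefore gives a Lichnerowicz formula,
\[D_0^*D_0=\nabla^*\nabla-\tfrac12c_2'(1\ox(1-\sigma))\nabla\nabla+w\nabla,\]
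with $w$ a smooth left multiplier. Here the second $\nabla$ may be taken to be the tensor product connection \eqref{product} below. Then the commutator of the middle term with $R_b$ is a right multiplier, so that term is a first order operator and \eqref{mean} applies to it. Finally, $\nabla^*\nabla-\Delta_l$ expands just as $\Delta_r-\Delta_l$ did. So $q_1$ is linear.
\end{proof}

From now on $\Omega$ denotes the smooth bimodule $CB$, $d$ denotes $Cd$, and smooth summands of bundles count as bundles. We still have $\Delta=d^*d$ modulo $\OP^1$, and $D=-ic'\nabla$ up to a smooth potential.

\section{Curvature}\label{Curvature}
A \emph{connection} on $E$ is a map $\nabla:E\to E\ox\Omega$ satisfying \eqref{connection}. This is a bimodule connection in the sense of \cite{b-m}, with a prescribed flip. We have just seen that connections exist, and any two differ by a smooth bimodule map. They extend to tensor products by
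\begin{equation}\label{product}
\nabla(x\ox y)=(1\ox\sigma_F)(\nabla x\ox y)+x\ox\nabla y.
\end{equation}
By naturality, the derivative $\nabla f=\nabla\circ f-(f\ox1)\nabla$ of a smooth bimodule map is a bimodule map, and it obeys the Leibniz rule for composites and tensor products. The bimodule maps between tensor powers of $\Omega$ form a symmetric tensor category with duals, so index notation applies to them.

For a connection on $\Omega$, the map $\F=(1-\sigma)\nabla d$ is a derivation. I call its symbol $T$ the \emph{torsion}.

\begin{thm}\label{LC}
Every connection on $\Omega$ satisfies $\nabla\sigma=0$. There is a unique one with $\nabla g=0$ and $T=0$.
\end{thm}
\begin{proof}
Put $K=\nabla\sigma$ and $\F_\Omega=(1-\sigma_2)\nabla\nabla:\Omega\to\Omega^{\ox3}$. The Leibniz rules give
\[[\F_\Omega,R_a]=R_{\F a},\qquad[\F_\Omega,L_a]=\sigma_1\sigma_2L_{\F a}+(1-\sigma_2)KL_{da}.\]
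So $\F_\Omega$ is a first order operator, and \eqref{mirror} reads
\[\sigma_1\sigma_2(T\ox1)+(1-\sigma_2)K=(1\ox T)\sigma.\]
The terms in $T$ cancel by naturality. Write $K_{ab}^{cdi}$, with $i$ the index of differentiation. We have shown that $K$ is symmetric in $d,i$. Differentiating $\sigma_1\sigma_2(g\ox1)=1\ox g$, the terms in $\nabla g$ cancel and leave $K_{ab}^{cdi}+K_{db}^{cai}=0$. A tensor symmetric in $d,i$ and antisymmetric in $a,d$ vanishes.

It follows that $\nabla g$ is symmetric in the two indices of $g$. Adding a bimodule map $\Gamma$ to $\nabla$ changes $(\nabla g,T)$ by the classical expressions in $\Gamma$. These define a linear isomorphism, as in the construction of the Christoffel symbols.
\end{proof}

It is convenient to pass to the frame bundle. The tensor functor of Lemma \ref{Tensors} determines, by the Tannakian construction \cite{nes}, a $*$-algebra $P$ with a locally finite action of $\mathrm O(p)$ and fixed algebra $\A$. It is spanned by the components $x_{i_1\dots i_k}$ of the tensors $x\in\Omega^{\ox k}$. Components multiply by tensor product, $\sigma$ permutes indices, and $g$ has components $\delta_{ij}$. The trace $\tau$ extends by averaging to a faithful trace on $P$. By naturality, $\Ze(P)$ consists of the components of central tensors.

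The connection of Theorem \ref{LC} defines derivations $X_i(x_J)=(\nabla x)_{Ji}$ of $P$. They transform as a vector under $\mathrm O(p)$, and they are $*$-derivations by uniqueness. Let $M_{ab}$ be the generators of $\so(p)$.

Let $\I$ be the space of weak limits of inner derivations of $P$. That is, $Y\in\I$ if $\sum\tau(Y(x_j)y_j)=0$ whenever $\sum[x_j,y_j]=0$. Such a $Y$ kills the center, and $\I$ is a $\Ze(P)$-module. The functional $\tau\circ X_i$ is a trace, and $\nabla$ has a smooth adjoint, so $\tau\circ X_i=\tau(\phi_i\,\cdot)$ with $\phi_i\in\Ze(P)$. It follows that $[X_i,\I]\subset\I$, and clearly $[M_{ab},\I]\subset\I$.

\begin{thm}\label{Cartan}
Modulo $\I$, the derivations $X_i$ and $M_{ab}$ $(a<b)$ are linearly independent over $\Ze(P)$, and
\[[X_i,X_j]=\sum_{a<b}R_{ijab}M_{ab},\qquad R_{ijab}\in\Ze(P).\]
So $R$ and all its covariant derivatives are central tensors, and they satisfy the Bianchi and Ricci identities.
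\end{thm}
\begin{proof}
\emph{Step 1: a cycle dual to $d$.} Work modulo finite sums of commutators with $\A$. The tensor $v_\cc=\sum_\cc a_0da_1\ox\dots\ox da_p$ is antisymmetric, because $(1+\sigma)(da\ox db)$ is the coboundary of $-\nabla d$. By Theorem \ref{Smooth}, $c(da)-i[D,a]$ is a smooth inner derivation, so $c_p(v_\cc)=c_p(v)$. As $c_p$ has a smooth left inverse on $\wedge^p\Omega=\A v$, we get $v_\cc=v$.

Now take $x_j=a_1$, and let $y_j\in\Omega$ be a suitable multiple of the contraction of $da_2\ox\dots\ox da_p\,a_0$ with $v^*$. Then $\sum dx_j\ox y_j=g$ modulo commutators. By \eqref{cob}, $\sum\tau([\theta,x_j]y_{ja})=0$ for all $\theta\in P$, so $\sum[x_j,y_j]=0$ exactly.

Pairing with this cycle, multiplied by central elements, shows that if $\sum z_iX_i+\sum z_{ab}M_{ab}\in\I$, then all $z_i=0$. Taking brackets with the $X_i$ then gives $z_{ab}=0$. This proves independence.

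Write $g=\sum\alpha_j\ox\beta_j$. The map $\omega\ox\eta\mapsto\eta\ox\omega$ is well defined modulo commutators. Applying $X_b$ to $\sum[x_j,y_{ja}]=0$, we therefore find
\begin{equation}\label{swap}
\sum_j\beta_{ja}\alpha_{jb}=\sum_jy_{ja}X_b(x_j)=\sum_jX_b(x_j)y_{ja}=\delta_{ab}\quad\text{modulo }[\A,P].
\end{equation}

\emph{Step 2: the bracket.} Let $Y=[X_i,X_j]$. On $\A$ it is a component of $\F$, which has symbol $0$. Let $e_n\in\A$ be an orthonormal eigenbasis of $\Delta$, with $\rho e_n=\rho_ne_n$. For $y\in P$ put
\[\Sigma_h(y)=\sum\rho_ne_nye_n^*,\qquad\Phi_h(y)=\sum\rho_nY(e_n)ye_n^*.\]
The pairing of $\Sigma_h(y)$ with $y'$ is $\Tr(L_{y'}^*R_y\rho)$. So $\Sigma_h(y)$ is bounded in $L^2$, and $\LIM\Sigma_h(y)=\mu\,\Pi y$ weakly. Here $\mu\in\Ze(M)$ is the invertible density of $\varphi$ with respect to $\tau$, and it commutes with $P$ by naturality.

For $U\in\OP^0$ on $\A$, define $U^t$ by $\tau(U(a)b)=\tau(aU^t(b))$. In either sum, applying $U$ to $e_n$ has the same effect as applying $U^t$ to $e_n^*$, up to $o(1)$ in $L^2$. Indeed, the difference is obtained by replacing $\rho$ with $[U,\rho]=h\rho^{1/2}O(1)\rho^{1/2}$, and $h\|Y\rho^{1/2}\|_\HS\to0$ by \eqref{mean}. Put $\theta_h=\Phi_h(1)$. Taking $U=L_x$ and $U=R_x$ for $x\in\A$ gives
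\[[\theta_h,x]=Y(x)\Sigma_h(1)+o(1),\qquad\Phi_h([x,y])=-\Sigma_h(Y(x)y)+o(1).\]
For $\omega\in\Omega$ take $U_j(x)=\sum_b\omega_bx\alpha_{jb}\in\A$, so that $\omega_ax=\sum_jU_j(x)\beta_{ja}$. Expanding $\sum\rho_nY(\omega_ae_n)e_n^*$ in two ways gives
\[Y(\omega_a)\Sigma_h(1)+\omega_a\theta_h=\sum_{j,b}\bigl(\Phi_h(\beta_{ja}\alpha_{jb})+\Sigma_h(Y(\beta_{ja})\alpha_{jb})\bigr)\omega_b+o(1).\]
By \eqref{swap}, the right side is $\theta_h\omega_a+\sum_b\Sigma_h(s_{ab})\omega_b+o(1)$, for certain $s_{ab}\in P$ independent of $\omega$.

So $[\theta_h,\cdot\,]$ stays bounded in $L^2$ on generators of $P$, and hence on every element. The derivation $Y-\LIM[\mu^{-1}\theta_h,\cdot\,]$ vanishes on $\A$ and sends $\omega_a$ to $\sum_b(\Pi s_{ab})\omega_b$. By Theorem \ref{Smooth}, $\Pi s_{ab}\in\Ze(P)$. This matrix is antisymmetric, because the derivation kills $\sum_j\alpha_{ja}\beta_{jb}=\delta_{ab}$. This proves the formula for the bracket.

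The Ricci identities are this formula applied to $\Ze(P)$. The Bianchi identities follow from the Jacobi identity and independence.
\end{proof}

\section{Rigidity}\label{Rigidity}
\begin{thm}\label{Homogeneous}
Suppose that $\Ze(\A)=\mathbb C$.
\begin{enumerate}
\item[(a)] The algebra $M$ is a factor. The space of first order operators on $S$, modulo pointwise limits of smooth potentials, is finite dimensional. The continuous derivations of $\A$, modulo approximately inner ones, span at most $p$ dimensions.
\item[(b)] There is a locally homogeneous Riemannian manifold of dimension $p$ whose tensors $\nabla^kR$, in a suitable frame, are those of Theorem \ref{Cartan} evaluated at a character of $\Ze(P)$.
\end{enumerate}
\end{thm}
\begin{proof}
(a) By Theorem \ref{Smooth}, $\Ze(\A)=\Pi\A$ is dense in $\Ze(M)$, so $M$ is a factor. Central vectors of a bundle then have scalar $\A$-valued inner products. So the number of independent ones is at most the $M$-dimension of the bundle. In particular, the space of possible symbols is finite dimensional. For derivations of $\A$ its dimension is at most $g^*g=p$.

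If $T_Z=0$, choose smooth left multipliers $\theta_n$ with $[Z-\theta_n,L_a]\to0$. Let $\theta_n'=\sum_jR_{(Z-\theta_n)u'_j}R_{u'_j}^*$, a smooth right multiplier. If $\psi=\sum a_ju'_j$ is the frame expansion of a spinor, then
\[(Z-\theta_n-\theta'_n)\psi=\sum_j[Z-\theta_n,L_{a_j}]u'_j\to0.\]

(b) The group $\mathrm O(p)$ acts ergodically on the commutative algebra $\Ze(P)$. So this is the algebra of representative functions on a homogeneous space $W=\mathrm O(p)/K$, and its derivations are vector fields. By Theorem \ref{Cartan}, $W\times(\R^p\oplus\so(p))$ is a Lie algebroid whose brackets are the structure equations of a Riemannian frame bundle. Cartan's realization theorem (see \cite{f-s}) says that such equations are locally realized by a frame on a manifold, with a map to $W$ through any given point. This gives a Riemannian metric whose tensors $\nabla^kR$ are pulled back from $W$. Since $W$ is one orbit, these tensors are the same at all points, up to a rotation. By Singer's theorem \cite{sin}, the metric is locally homogeneous.
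\end{proof}
The Dirac operator of any other geometry on the bimodule $S$ is a first order operator, by the closed graph theorem. So (a) applies to all of them.

In general the curvature varies over the center. The next theorem bounds the number of directions in which it can vary.

\begin{thm}\label{Killing}
Let $e\in\Ze(M)$ be the projection onto the type II part of $M$. Then
\[e\,dz_1\wedge\dots\wedge dz_{p-1}=0\qquad\text{for all }z_1,\dots,z_{p-1}\in\Ze(\A).\]
For $p=1$ this means that $e=0$.
\end{thm}
\begin{proof}
I prove the statement for $q$ self-adjoint central elements, first with $q=p$ and then with $q=p-1$. A central $1$-form $\omega$ gives a derivation $X_\omega=g^*L_\omega d\in\OP^1$ of $\A$, with $d^*L_\omega=-X_\omega$ modulo $\OP^0$. If $q=p$, put $X=0$. If $q=p-1$, put $X=X_\nu$, where $\nu$ is the Hodge dual of $dz_1\wedge\dots\wedge dz_q$. Since $c_p(v)=i^p\gamma$, the volume form is real up to a constant, so $X$ is a $*$-derivation. It kills each $z_j$. Put $G_{jk}=g^*(dz_j\ox dz_k)\in\Ze(\A)$. We must show that $e\det G=0$.

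\emph{Step 1: an estimate along the level sets of $z$.} Fix $\epsilon>0$. The algebra $\A$ is closed under smooth functional calculus, because $\OP^0$ is. Let $\chi$ be a real smooth function of $\det G$ that vanishes near $0$ and equals $1$ above $\epsilon/2$. Put $V_j=\chi^2\sum_k(G^{-1})_{jk}X_{dz_k}$ and $\psi=\chi(\det G)^{-1/2}$. Then $[V_j,z_k]=\chi^2\delta_{jk}$. Decomposing the identity of $\Omega$ along the $dz_j$ and $\nu$ gives
\[\tfrac12\sum_jV_j[\Delta,z_j]=\chi^2\Delta-X^*\psi^2X\quad\text{modulo }\OP^1.\]
With $\varrho=h^qr^N$ and $\tilde\varrho=2Nh^2r\varrho$, equation \eqref{res} now gives
\begin{equation}\label{partial}
\chi^2h\partial_h\varrho=\sum_j[V_j\varrho,z_j]-X^*\psi\tilde\varrho\psi X+h\varrho^{1/2}O(1)\varrho^{1/2}.
\end{equation}

For $x\in\A$ supported where $\det G\ge\epsilon$, put $x_s=e^{is\cdot z}x$ and
\[n_h(x)=\int_{\R^q}\langle x_s,\varrho x_s\rangle\,ds.\]
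Iterating $is_jx_s=V_j(x_s)-(V_jx)_s$ shows that $\|r^{N/2}x_s\|=O((1+h|s|)^{-N})$. For fixed $t=hs$, the operator $h^2e^{-is\cdot z}\Delta e^{is\cdot z}$ tends to $G(t,t)$ on smooth vectors. By dominated convergence, $n_h(x)$ tends to
\[n_0(x)=\int\langle x,(1+G(t,t))^{-N}x\rangle\,dt,\]
which is comparable to $\|x\|^2$. The commutators in \eqref{partial} contribute total derivatives in $s$, so
\[-h\,n_h(Xx)-n_h(x)\lesssim\partial_hn_h(x)\lesssim n_h(x).\]
The second inequality gives $n_h(x)\lesssim\|x\|^2$. Integrating the first then gives, for all small $h$,
\begin{equation}\label{key}
\|x\|^2\lesssim n_h(x)+h^2\|Xx\|^2.
\end{equation}

Now $n_h(x)=\sum_n\varrho_n\int|\langle e_n,e^{is\cdot z}x\rangle|^2ds$. By Plancherel's theorem, $x$ lies in the absolutely continuous subspace $\int^\oplus\Hi_\zeta\,d\zeta$ of $z$, and
\[n_h(x)=(2\pi)^q\int\langle x_\zeta,K_\zeta x_\zeta\rangle\,d\zeta,\qquad K_\zeta=\sum_n\varrho_n|e_{n,\zeta}\rangle\langle e_{n,\zeta}|.\]
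Since $\int\Tr K_\zeta\,d\zeta\le\Tr\varrho$, almost every $K_\zeta$ is compact.

\emph{Step 2: $q=p$.} Let $e'$ be the product of $e$ with the spectral projection $\det G>2\epsilon$. By continuity, \eqref{key} holds on $e'L^2\A$. So the fibers of this space are finite dimensional. It therefore has finite multiplicity over $\Ze(M)$, and $e'M$ is of type I. Hence $e'=0$.

\emph{Step 3: $q=p-1$.} Since $X\in\OP^1$ and $X+X^*\in\OP^0$, the usual energy estimate shows that $X$ generates a one-parameter group on every $H^s$. This group consists of $*$-automorphisms of $\A$. They extend to $M$ and so fix $e$. By Step 2, $e\,X(z')=0$ for all $z'\in\Ze(\A)$, which is dense in $\Ze(M)$. So the flow fixes the center of $eM$ pointwise and preserves its trace.

Thus $X$ is skew-adjoint on $e'L^2\A$ and commutes with the center, and \eqref{key} extends to its domain. On a spectral subspace $|X|\le\lambda$, choosing $h$ small gives $\|x\|^2\lesssim n_h(x)$. So this subspace has finite multiplicity over $\Ze(M)$. If $e'\ne0$, the central decomposition then yields a II$_1$ factor with a trace-preserving flow whose generator has compact resolvent.

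No such factor exists. The fixed point algebra would be finite dimensional. On the corner given by one of its minimal projections, the flow would be ergodic. Each eigenspace would then be spanned by a unitary, and the eigenvalues would form a discrete subgroup of $i\R$. So this corner would be generated by one unitary, and would be abelian.
\end{proof}

\section{Examples and Counterexamples}\label{Examples}
\subsection{Isospectral Deformations}
Let $\mathbb T^2$ act effectively by isometries on a closed connected spin manifold of dimension $p$. Its deformation by an irrational parameter is a geometry \cite{c-l,c-dv} of type II. The center consists of the invariant functions, and $p-2$ of these are independent. So Theorem \ref{Killing} is sharp for every $p\ge2$. The undeformed manifold shows that the type hypothesis is needed.

\subsection{The Noncommutative Torus}
Let $\A$ be a smooth noncommutative $p$-torus with trivial center, and take \emph{any} geometry of dimension $p$ over it. The $p$ canonical derivations are independent modulo approximately inner ones, as one sees from $\tau(u^*\partial u)$ for the generating unitaries $u$. Their symbols therefore form a central frame of $\Omega$. Since the derivations commute, the connection that makes this frame parallel has no torsion, and $R=0$. So every such geometry is flat. This explains why curved noncommutative tori, such as those of \cite{c-m2}, have to modify the axioms.

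For Liouville parameters there are approximately inner derivations that are not inner \cite{b-e-j}. So limits of potentials cannot be replaced by potentials in Theorem \ref{Homogeneous}.

\subsection{The Podle\'s Sphere}
The standard Podle\'s sphere passes Hawkins' metric condition but fails his condition on integration \cite{haw1}. Its natural braiding has $\sigma^2\ne1$ \cite{m-r}. This does not contradict Lemma \ref{Tensors}, because its invariant state is not a trace, so its standard spectral triple is outside Definition \ref{geometry}.

\section{Conclusions}
Under Connes' axioms, the gravitational field lives on the center of the algebra. If the center is trivial, the symbol of the Dirac operator has finitely many parameters and the curvature is homogeneous. A four dimensional geometry of type II has at most two independent curvature scalars, whereas a generic metric has four. So making the noncommutativity nonperturbative does not avoid the rigidity that Hawkins found. To describe a generic gravitational field, one must either keep the algebra of type I, as in almost commutative models, or give up one of the axioms.

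This is a local structure theory and not a classification. I have not shown that two of the symmetries commute, as they do in \cite{haw2}, nor that every geometry is obtained by deforming a matrix bundle. I expect that the homogeneous model in Theorem \ref{Homogeneous} is always a nilpotent Lie group, but this is not proved here. The argument also leaves out Lorentzian signature, and orientation cycles with coefficients in $\A\ox_{\mathbb C}\A^{\mathrm{op}}$, which are used to accommodate Higgs fields.

\end{document}
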